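\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{N}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmq}[thm]{Remark}

\begin{document}

\title{Counting quadratic fields with ideal classes of order $m$:\\ from the exponent $1/m$ to the exponent $3/(2m)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
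\maketitle

\begin{abstract}
We count, up to discriminant $X$, the real quadratic fields whose class group contains $\Z/m\Z$ and the imaginary quadratic fields whose class group contains $(\Z/m\Z)^2$. For general $m$ the known lower bounds have exponent $1/m$, and Levin suggested that $3/(2m)$ might be attainable. We prove the lower bound $X^{3/(2m)-\eps}$ for every composite $m\geq 6$. For prime $m\geq 5$ we obtain the exponent $\frac{3}{2m}-\frac{1}{2m(m-1)}$, and for prime $m\geq 29$ we reach $3/(2m)$ along a sequence of values of $X$. All the results are unconditional.
\end{abstract}


\section{Introduction}

Let $m\geq 2$ be an integer. We write $N_m^+(X)$ for the number of real quadratic fields $K$ with $d_K\leq X$ whose class group contains $\Z/m\Z$, and $N_m^-(X)$ for the number of imaginary quadratic fields $K$ with $|d_K|\leq X$ whose class group contains $(\Z/m\Z)^2$. Yamamoto \cite{Yam} proved that both functions tend to infinity. This paper is about the following question, which goes back to Levin \cite[\S 5.3]{Lev}.

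\begin{question}
\label{mainQ}
Is it true that $N_m^{\pm}(X)\gg X^{\frac{3}{2m}-\eps}$ for every $\eps>0$?
\end{question}

Here $d_K$ is the discriminant of $K$. We also write $\OO_K$ for its ring of integers and $\Cl(K)$ for its class group in the ordinary sense. A statement about $N_m^\pm$ is meant for both signs. The two counting problems are usually studied together, because each calls for two independent elements of $K^\times/K^{\times m}$ which generate $m$-th powers of ideals; in a real field, one of them may come from a unit.

The Cohen--Lenstra heuristics suggest that $N_m^\pm(X)$ has the order of $X$, but far less is known. Improving on Murty \cite{Mur}, Yu \cite{Yu1} showed that $N_m^+(X)\gg X^{1/m-\eps}$ for odd $m$, and Byeon \cite{By1} obtained the same bound for $N_m^-(X)$. For even $m$, Chakraborty, Luca and Mukhopadhyay \cite{CLM} showed that $N_m^+(X)\gg X^{1/m}$. Kulkarni and Levin \cite{KL} then proved
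$$
N_m^\pm(X)\gg X^{1/m}/(\log X)^2
$$
for all $m$. To our knowledge, the exponent $1/m$ has been improved unconditionally only for special values of $m$ (see Remark~\ref{rmq:intro}). Assuming a conjecture on square-free values of polynomials in several variables, Ouyang, Song and Zhang \cite{OSZ} obtained $N_m^-(X)\gg X^{1/(m-1)-\eps}$ for odd $m\geq 5$.

The exponent $1/m$ comes from binary forms of degree $2m$. The exponent in Question~\ref{mainQ} comes from the ternary form
\begin{equation}
\label{eq:ternary}
u^{2m}+v^{2m}+w^{2m}-2u^mv^m-2v^mw^m-2w^mu^m,
\end{equation}
which Levin proposed for this purpose. There are about $T^3$ triples of size $T$, and they give discriminants of size at most about $T^{2m}$. The difficulty is to show that they give nearly $T^3$ \emph{different} fields, since the square-free sieve is not available for a ternary form of large degree.

We get around this difficulty in two ways:
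\begin{enumerate}
\item[---] we twist \eqref{eq:ternary} so that a large prime, from which $(v,w)$ can be recovered, is forced to ramify (Theorem~\ref{thm1});
\item[---] when this prime determines $(v,w)$ only in part, we bound the remaining coincidences by the determinant method (Theorem~\ref{thm2}).
\end{enumerate}

Our main results are the following.

\begin{thm}
\label{thm1}
Let $e$ be a positive divisor of $m$ such that $m\geq 2e+2$, and put
$$
\vartheta(m,e)=\frac{3}{2m}+\frac{e-2}{2m(m-e)}.
$$
Then, for every $\eps>0$ and all large $X$,
$$
N_m^\pm(X)\gg_{m,\eps} X^{\vartheta(m,e)-\eps}.
$$
If $m$ is odd, the same lower bound holds for $N_{2m}^\pm(X)$.
\end{thm}

One may take $e=1$ for any $m\geq 4$, and this gives the exponent
$$
\vartheta(m,1)=\frac{3}{2m}-\frac{1}{2m(m-1)}=\frac{3m-4}{2m(m-1)}.
$$
For $m\geq 5$ it is larger than $1/(m-1)$, so the conditional bound of \cite{OSZ} holds unconditionally. As soon as $e\geq 2$, we have $\vartheta(m,e)\geq 3/(2m)$.

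\begin{cor}
\label{cor1}
Question~\ref{mainQ} has a positive answer for every composite $m\geq 6$.
\end{cor}

When $m$ is prime, Theorem~\ref{thm1} misses the exponent $3/(2m)$ by $\frac{1}{2m(m-1)}$. For large $m$ we can close this gap along a sequence of values of $X$.

\begin{thm}
\label{thm2}
Let $m\geq 27$ be odd. Then
$$
\limsup_{X\to\infty}\frac{\log N_m^\pm(X)}{\log X}\geq \frac{3}{2m}.
$$
\end{thm}

\begin{rmq}
\label{rmq:intro}
\begin{enumerate}
\item[a)] For small $m$, a positive answer to Question~\ref{mainQ} follows from earlier work. For $m=2$ one has genus theory, for $m=4$ see \cite{FK}, for $m=3$ see \cite{HB07,Yu2}, and for $m=5,7$ see \cite{By2,By3,BLT}. For imaginary fields and $m$ a power of $2$, Smith \cite{Smi} obtains a positive proportion.
\item[b)] We do not settle Question~\ref{mainQ} for primes $m\geq 11$. For these, the exponent that we prove for \emph{all} large $X$ is $\vartheta(m,1)$. Theorem~\ref{thm2} gives the full exponent for arbitrarily large $X$, except when $m\in\{11,13,17,19,23\}$.
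\item[c)] Several of our tools are borrowed. The use of two norm relations, and of auxiliary primes to prove their independence, is due to Yamamoto \cite{Yam}. Distinguishing quadratic fields by a large prime found through a lattice is an idea of Stewart and Top \cite{ST}. A second moment argument was used to count fields by Soundararajan \cite{Sou}. The determinant method is due to Bombieri and Pila \cite{BP}, and was extended to surfaces in \cite{HB02,Pil}.
\end{enumerate}
\end{rmq}

In Section~\ref{sec:classes} we define the twisted family and construct the ideal classes. In Section~\ref{sec:param} we choose the parameters, and in Section~\ref{sec:coinc} we bound the number of times a field can occur. The main results are proved in Section~\ref{sec:main}; Theorem~\ref{thm1} does not need \S\ref{subsec:two}. Section~\ref{sec:relation} compares our family with the earlier ones.


\section{Ideal classes attached to a twisted ternary form}
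\label{sec:classes}

From now on $m\geq 4$.

\subsection{A family of quadratic fields}

\begin{dfn}
A \emph{datum} is a quadruple $P=(v,w,\lambda,\kappa)$ of positive integers such that:
\begin{enumerate}
\item $v>w$ and $\gcd(v,w)=1$;
\item $\lambda$ is odd and square-free, with at least three prime factors;
\item $\lambda\kappa$ divides $v^m-w^m$.
\end{enumerate}
We then put $b=v^m$, $c=w^m$, $A=\lambda\kappa^2$, $\nu=(b-c)/(\lambda\kappa)$, and
$$
f_P(x)=\lambda\left(\lambda\kappa^2x^{2m}-2(b+c)x^m+\lambda\nu^2\right)\in\Z[x].
$$
For an integer $u\geq 1$ we put $a=Au^m$. We say that $u$ is \emph{admissible} for $P$ if
\begin{equation}
\label{eq:adm}
\gcd(u,\,b-c)=1\qquad\text{and}\qquad \gcd(vw,\,b+c-a)=1.
\end{equation}
\end{dfn}

Expanding both sides, one finds
\begin{equation}
\label{eq:disc}
\kappa^2f_P(x)=(Ax^m-b-c)^2-4bc.
\end{equation}

\begin{lem}
\label{lem:powers}
Let $u$ be admissible for $P$, and let $K=K_{P,u}=\Q(\sqrt{f_P(u)})$.
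\begin{enumerate}
\item[1)] The field $K$ is quadratic, and every prime factor of $\lambda$ ramifies in $K$.
\item[2)] Let $\beta\in K$ be a root of
\begin{equation}
\label{eq:beta}
t^2-(b+c-a)t+bc,
\end{equation}
and let $\gamma=(c-\beta)^2/A$. Then $\beta$ and $\gamma$ belong to $\OO_K$, and there are ideals $\mathfrak b$, $\mathfrak c$ with $(\beta)=\mathfrak b^m$ and $(\gamma)=\mathfrak c^m$.
\end{enumerate}
\end{lem}

\begin{proof}
1) Let $s$ be a prime factor of $\lambda$. It is odd and divides $b-c$, so it divides neither $c$ nor $u$. Hence $f_P(u)/\lambda\equiv -4cu^m\not\equiv 0\pmod s$, and $s$ divides $f_P(u)$ exactly once.

2) By \eqref{eq:disc}, the polynomial \eqref{eq:beta} has discriminant $\kappa^2f_P(u)$, so its roots generate $K$. An element of $\OO_K$ whose trace and norm are coprime is coprime to its conjugate. If its norm is moreover an $m$-th power, it generates the $m$-th power of an ideal. By \eqref{eq:adm} this applies to $\beta$, which has trace $b+c-a$ and norm $(vw)^m$.

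The element $c-\beta$ has norm $ac$ and trace $a-b+c=\lambda\kappa(\kappa u^m-\nu)$. Therefore
$$
\Nm(\gamma)=(uw)^{2m},\qquad \Tr(\gamma)=\lambda(\kappa u^m-\nu)^2-2(uw)^m,
$$
and $\gamma\in\OO_K$. Suppose that a prime $s$ divides both numbers. Then $s$ divides $uw$ and $a-b+c$. If $s\mid u$, then $s\mid b-c$. If $s\mid w$, then $s\mid b+c-a$. Both cases contradict \eqref{eq:adm}.
\end{proof}

\subsection{Independence of the two classes}

We fix two distinct primes $r_1,r_2>2^m$, both congruent to $1$ modulo $2m$, and a primitive root $g_i$ modulo $r_i$. Put $R=r_1r_2$, and define $A_0$ modulo $R$ by
$$
A_0\equiv(1-g_1)(1-2^mg_1^{-1})\pmod{r_1},\qquad A_0\equiv(1-2^m)^2g_2^{-1}\pmod{r_2}.
$$
As $g_1$ is not an $m$-th power modulo $r_1$, the class $A_0$ is invertible. We shall impose the congruences
\begin{gather}
v\equiv 2,\qquad w\equiv 1,\qquad A\equiv A_0\pmod R, \label{eq:congP}\\
u\equiv 1\pmod{r_1},\qquad u\equiv 0\pmod{r_2}. \label{eq:congu}
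\end{gather}

\begin{prop}
\label{prop:classes}
Let $u$ be admissible for $P$, assume \eqref{eq:congP} and \eqref{eq:congu}, and let $K=K_{P,u}$. Then $\Cl(K)$ contains $(\Z/m\Z)^2$ if $K$ is imaginary, and $\Z/m\Z$ if $K$ is real. If $m$ is odd, the same is true with $2m$ in place of $m$.
\end{prop}

\begin{proof}
Modulo $r_1$, the polynomial \eqref{eq:beta} has the roots $g_1$ and $2^mg_1^{-1}$. They are distinct, because $g_1^2$ is not an $m$-th power. Modulo $r_2$, it has the distinct roots $2^m$ and $1$. So there are primes $\mathfrak r_1$, $\mathfrak r_2$ of $K$, with residue fields $\F_{r_1}$, $\F_{r_2}$, such that
$$
\beta\equiv g_1,\quad \gamma\not\equiv 0\pmod{\mathfrak r_1},\qquad\qquad
\beta\equiv 2^m,\quad \gamma\equiv g_2\pmod{\mathfrak r_2}.
$$
In both residue fields $-1$ is an $m$-th power. If $\pm\beta^i\gamma^j$ is an $m$-th power in $K$, reduction modulo $\mathfrak r_2$ gives $m\mid j$, and then reduction modulo $\mathfrak r_1$ gives $m\mid i$. Thus $(i,j)\mapsto\beta^i\gamma^j$ embeds $(\Z/m\Z)^2$ in $K^\times/\pm K^{\times m}$.

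This embedding sends the kernel of the morphism
$$
(\Z/m\Z)^2\longrightarrow\Cl(K),\qquad (i,j)\longmapsto[\mathfrak b^i\mathfrak c^j]
$$
into the image of $\OO_K^\times$. If $K$ is imaginary, then $\OO_K^\times=\{\pm1\}$, since at least three primes ramify, and the kernel is trivial. If $K$ is real, the kernel is cyclic. It then lies in a direct summand isomorphic to $\Z/m\Z$, so the image has an element of order $m$.

Finally, since at least three primes ramify, genus theory shows that the $2$-rank of $\Cl(K)$ is at least $2$ in the imaginary case and at least $1$ in the real case. This gives the last assertion.
\end{proof}


\section{Choice of the parameters}
\label{sec:param}

\subsection{Notation and a sieve lemma}

We treat two settings at once, one for each theorem:
\begin{enumerate}
\item[(I)] $e\mid m$, $m\geq 2e+2$ and $\delta=0$;
\item[(II)] $m\geq 27$ is odd, $e=1$ and $\delta=1/2$.
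\end{enumerate}
We fix $\eta$ with $0<\eta<1/4$. Implied constants, including those in expressions $T^{O(1)}$, may depend on $m$ and $\eta$, and $T$ is a real number which is large in terms of $m$ and $\eta$. We put
\begin{equation}
\label{eq:UY}
U=T^{(m-2e-2-\delta+\eta)/m},\qquad Y=T^{2m-2e-2\delta}.
\end{equation}
Note that $T^{\eta/m}\leq U\leq T$.

Let $\omega(n)$ be the number of prime factors of $n$. We use freely that the number of divisors of $n$, and $k^{\omega(n)}$ for fixed $k$, are $O(n^\eps)$ for every $\eps>0$.

\begin{lem}
\label{lem:sieve}
Let $k,n\geq 1$. For each prime $s\mid n$ with $s\nmid R$, let $\Omega_s$ be a proper subset of $\Z/s\Z$ with at most $k$ elements. In an interval of length $L$, the number of integers which lie in a given class modulo $R$ and in none of the $\Omega_s$ is at least
$$
(k+1)^{-\omega(n)}L/R-(k+1)^{\omega(n)}.
$$
\end{lem}

\begin{proof}
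By inclusion-exclusion, this number differs from $(L/R)\prod_s(1-\#\Omega_s/s)$ by at most $\prod_s(1+\#\Omega_s)$. Since $\#\Omega_s\leq\min(k,s-1)$, we have $1-\#\Omega_s/s\geq 1/(k+1)$.
\end{proof}

\subsection{Data with a prescribed ramified prime}

Fix two distinct primes $\ell_1,\ell_2\equiv 1\pmod m$ which do not divide $R$. We call \emph{label} a pair $(\ell,\mu)$ in which $\ell$ is a prime with
$$
T^{2-\delta-\eta}\leq \ell\leq 2T^{2-\delta-\eta},\qquad \ell\equiv 1\pmod m,\qquad \ell_1\ell_2\ell\,(2^e-1)^2\equiv A_0\pmod R,
$$
and $\mu$ is as follows: in setting (I), $\mu=1$; in setting (II), $\mu$ is a prime with $T^{1/2}\leq\mu\leq 2T^{1/2}$ and $\mu\equiv1\pmod{mR}$. Note that $\ell>T$. By the prime number theorem for arithmetic progressions, there are $\gg T^{2-\eta}/(\log T)^2$ labels.

\begin{prop}
\label{prop:data}
There is a set $\cP$ of data satisfying \eqref{eq:congP}, with $\#\cP\gg T^{2-2\eta}$, such that:
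\begin{enumerate}
\item[1)] for each $P\in\cP$ we have $3T\leq v\leq 4T$ and $T\leq w\leq 2T$, and $vw$ is not a square;
\item[2)] each $P\in\cP$ comes with a label $(\ell,\mu)$ such that
$$
\lambda=\ell_1\ell_2\ell,\qquad \kappa=\mu(v^e-w^e),\qquad \gcd(\mu,v-w)=1,
$$
and different data have different labels;
\item[3)] each pair $(v,w)$ occurs in $O(1)$ elements of $\cP$.
\end{enumerate}
\end{prop}

\begin{proof}
Given a label, let $Q=\ell_1\ell_2\ell\mu$. This integer is square-free and prime to $R$, and $Q\asymp T^{2-\eta}$. Choose an integer $\zeta$ which has order $m$ modulo each prime factor of $Q$, and let
$$
\Lambda=\{(v,w)\in\Z^2 : v\equiv\zeta w\pmod Q\}.
$$
This is a lattice of index $Q$. If $\Phi_m$ is the homogeneous cyclotomic polynomial, then $Q$ divides $\Phi_m(v,w)$ for all $(v,w)\in\Lambda$.

If $(v,w)$ is a non-zero vector of length $O(T)$, then $\Phi_m(v,w)$ is a non-zero integer of size $O(T^m)$, so it has $O(1)$ prime factors $\geq T^{1/2}$. Hence
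\begin{equation}
\label{eq:fewlabels}
\text{a non-zero vector of length $O(T)$ lies in the lattices of $O(1)$ labels.}
\end{equation}
In particular, only $O(T^{2-4\eta/3})$ labels have a lattice containing a non-zero vector of length at most $T^{1-2\eta/3}$. We discard them. For each remaining label, take a reduced basis $\mathbf e_1=(v_1,w_1)$, $\mathbf e_2=(v_2,w_2)$ of $\Lambda$. Since $|\mathbf e_1||\mathbf e_2|\ll Q$, both vectors have length $O(T^{1-\eta/3})$.

Write $(7T/2,3T/2)=i^*\mathbf e_1+j^*\mathbf e_2$ with real $i^*,j^*=O(T)$. If $i,j$ are integers with $|i-i^*|,|j-j^*|\leq T^{\eta/4}$, then $(v,w)=i\mathbf e_1+j\mathbf e_2$ satisfies the inequalities in 1). Since $Q$ is prime to $R$, the condition $(v,w)\equiv(2,1)\pmod R$ amounts to prescribing $i$ and $j$ modulo $R$.

By Lemma~\ref{lem:sieve} we can choose such a $j$ prime to $Q$; in particular $j\neq0$. Let $s$ be a prime factor of $Q$. As $(\zeta,1)\in\Lambda$, the prime $s$ does not divide both $w_1$ and $w_2$. So $iw_1+jw_2\equiv 0\pmod s$ holds for at most one class of $i$ modulo $s$. Applying Lemma~\ref{lem:sieve} with $n=|j|Q$, we can therefore choose $i$ so that $w$ is prime to $Q$, and so that every common prime factor of $i$ and $j$ divides $R$.

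Then $v$ and $w$ are coprime. Indeed, a common prime factor $s$ would divide neither $R$ nor $Q$. We would then have $(v,w)/s\in\Lambda$, and $s$ would divide $i$ and $j$.

Define $\lambda$ and $\kappa$ as in 2). The polynomial $(x^e-y^e)\Phi_m(x,y)$ divides $x^m-y^m$, so $\lambda\kappa=Q(v^e-w^e)$ divides $v^m-w^m$. We have thus attached a datum to the label, and it satisfies \eqref{eq:congP}. Also $v-w\equiv(\zeta-1)w\pmod Q$ is prime to $Q$, hence to $\mu$.

Property 3) follows from \eqref{eq:fewlabels}. Finally, if $vw$ is a square then so are $v$ and $w$. This happens for $O(T)$ data, which we discard.
\end{proof}

\subsection{The set of specialisations}

Put $\sigma=1$ when counting imaginary fields, and $\sigma=6$ when counting real fields. For $P\in\cP$, let
$$
J_P=\{x>0 : \sigma b\leq Ax^m\leq\sigma b+c\},
$$
and let $\cU_P$ be the set of admissible integers $u\in J_P$ which satisfy \eqref{eq:congu}. Finally, let
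$$
\cS=\{(P,u) : P\in\cP,\ u\in\cU_P\}.
$$

\begin{lem}
\label{lem:S}
\begin{enumerate}
\item[1)] The length and the endpoints of the interval $J_P$ are $\asymp U$.
\item[2)] The polynomial $f_P(Ux)/Y$ has coefficients $O(1)$. On $J_P$ we have $|f_P|\asymp Y$, with $f_P<0$ if $\sigma=1$ and $f_P>0$ if $\sigma=6$.
\item[3)] We have $\#\cS\gg T^{2-3\eta}U$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\kappa\asymp T^{e+\delta}$ and $A\asymp T^{2e+2+\delta-\eta}$. Hence
$$
b\asymp c\asymp AU^m\asymp T^m,\qquad \kappa^2Y\asymp T^{2m}.
$$
This gives 1) and, by \eqref{eq:disc}, the first assertion of 2). Let $x\in J_P$, and recall that $c<b$. If $\sigma=1$, then $|Ax^m-b-c|\leq c$, so $\kappa^2f_P(x)\leq -3bc$. If $\sigma=6$, then $Ax^m-b-c\geq 4b$, so $\kappa^2f_P(x)\geq 12b^2$. This proves 2).

For 3), put $n=vw(b-c)$, which is prime to $R$ by \eqref{eq:congP}. At a prime $s\mid b-c$, condition \eqref{eq:adm} excludes only $u\equiv0$. A prime $s\mid vw$ divides none of $b-c$, $A$ and $b+c$. At such a prime, \eqref{eq:adm} excludes the solutions of $Au^m\equiv b+c$; there are at most $m$ of them, and $0$ is not one. Since $(m+1)^{\omega(n)}\ll T^{\eta/(3m)}$ and $U\geq T^{\eta/m}$, Lemma~\ref{lem:sieve} gives $\#\cU_P\gg UT^{-\eta}$.
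\end{proof}

By Proposition~\ref{prop:classes}, every field $K_{P,u}$ with $(P,u)\in\cS$ is of the kind that we wish to count, and its discriminant is $O(Y)$.


\section{Coincidences between the fields}
\label{sec:coinc}

\subsection{One datum}

\begin{lem}
\label{lem:one}
Let $K$ be a quadratic field. Uniformly in $K$, the following holds.
\begin{enumerate}
\item[1)] For each $P\in\cP$, there are $O(T^\eta)$ integers $u\in\cU_P$ with $K_{P,u}=K$.
\item[2)] As $(P,u)$ runs through the elements of $\cS$ with $K_{P,u}=K$, the prime $\ell$ in the label of $P$ takes $O(1)$ values.
\end{enumerate}
\end{lem}

\begin{proof}
1) The element $\beta$ of Lemma~\ref{lem:powers} determines $u$ through its trace. It generates an ideal of norm $bc$, and the number of such ideals is at most the number of divisors of $bc$. If $K$ is imaginary, each ideal has at most six generators. Suppose that $K$ is real. By \eqref{eq:beta} both conjugates of $\beta$ are $O(T^m)$, and their product is $bc\asymp T^{2m}$, so both have absolute value $\asymp T^m$. The fundamental unit is at least $(1+\sqrt5)/2$, so each ideal has $O(1)$ generators of this size.

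2) The prime $\ell$ exceeds $T$ and divides $d_K$, which is $O(T^{2m})$.
\end{proof}

\subsection{Two data}
\label{subsec:two}

In this subsection we are in setting (II). For a second datum $P'$, we write $v'$, $w'$, $\ell'$, $\mu'$ for the corresponding quantities.

\begin{lem}
\label{lem:irred}
Let $P\in\cP$, and let $L$ be a number field in which $\mu$ is unramified and $vw$ is not a square. Then $f_P$ is irreducible over $L$.
\end{lem}

\begin{proof}
By \eqref{eq:disc}, the roots of $f_P$ are the solutions of $Ax^m=b+c\pm2\sqrt{bc}$. Since $m$ is odd, $L'=L(\sqrt{bc})=L(\sqrt{vw})$ is quadratic over $L$. The prime $\mu$ divides $b-c$, so it does not divide $2vw$, and it is unramified in $L'$. Let $\mathfrak p$ be a prime of $L'$ above $\mu$. The sum of the two numbers $b+c\pm2\sqrt{bc}$ is congruent to $4c$ modulo $\mu$, so one of them, say $\theta$, is a unit at $\mathfrak p$. As $\mu^2$ divides $A$ exactly, $\theta/A$ has valuation $-2$ at $\mathfrak p$. This is prime to $m$, so a root $\xi$ of $x^m-\theta/A$ has degree $m$ over $L'$. Since $L(\xi)$ contains $L'$, the degree of $\xi$ over $L$ is $2m$.
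\end{proof}

In particular $f_P$ is irreducible over $\Q$, and $L_P=\Q[x]/(f_P)$ is a field of degree $2m$. We say that a pair $(P,P')\in\cP^2$ is \emph{generic} if $f_{P'}$ is irreducible over $L_P$.

\begin{lem}
\label{lem:generic}
There are $O(T^{2+\eta})$ pairs $(P,P')$ with $\ell=\ell'$ which are not generic.
\end{lem}

\begin{proof}
The field $L_P$ contains $\Q(\sqrt{vw})$, and it has no other quadratic subfield because $4\nmid 2m$. By Lemma~\ref{lem:irred}, if $(P,P')$ is not generic, then either $vwv'w'$ is a square or $\mu'$ ramifies in $L_P$.

In the first case $vwv'w'=h^2$ with $h\ll T^2$. This leaves $O(T^{2+\eta})$ quadruples $(v,w,v',w')$, and each comes from $O(1)$ pairs. In the second case $\mu'$ divides the discriminant of $f_P$, a non-zero integer of size at most $T^{O(1)}$. So for each of the $O(T^2)$ data $P$ there are $O(1)$ choices of $\mu'$, and the label $(\ell,\mu')$ determines $P'$.
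\end{proof}

For $(P,u)\in\cS$ we write $f_P(u)=dz^2$, with $d$ square-free and $z=z(P,u)\geq1$. Thus $K_{P,u}=\Q(\sqrt d)$.

We need the following theorem of Bombieri and Pila \cite{BP}: an absolutely irreducible plane curve of degree $n\geq 2$ has $O_{n,\eps}(B^{1/n+\eps})$ integral points in a square of side $B\geq1$, uniformly in the coefficients of the curve. The same bound holds for a curve which is irreducible over $\Q$ but not absolutely irreducible, since it has $O_n(1)$ rational points by B\'ezout's theorem.

\begin{prop}
\label{prop:two}
Let $(P,P')$ be generic, and let $1\leq Z\leq T^m$. The number of $(u,u')\in\cU_P\times\cU_{P'}$ such that $K_{P,u}=K_{P',u'}$ and $z(P,u),z(P',u')\leq 2Z$ is
$$
\ll T^{5\eta}\,U^{\frac38+\frac1{2m}}\,Z^{\frac3m}.
$$
\end{prop}

\begin{proof}
Put $f=f_P$ and $g=f_{P'}$. We call the pairs to be counted \emph{solutions}. A solution satisfies $f(u)=dz^2$ and $g(u')=dz'^2$ with the same $d$. Let
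$$
M=\left\lceil T^\eta U^{3/16}Z^{3/(2m)}\right\rceil,
$$
and cut $J_P\times J_{P'}$ into $M^2$ rectangles by dividing each side into $M$ equal parts. It suffices to show that each rectangle contains $O(T^{3\eta}U^{1/(2m)})$ solutions. We fix one rectangle.

\medskip\noindent\emph{Step 1: a determinant vanishes.}
Let $k$ be a large integer, to be chosen in terms of $m$ and $\eta$. There are $N=8m^2k^2$ triples $(i,j,l)$ with
\begin{equation}
\label{eq:monomials}
0\leq i<mk,\qquad 0\leq j<2m,\qquad 0\leq l<4k.
\end{equation}
Consider the integer matrix with entries $u^iu'^jz^lz'^{4k-l}$, whose columns are indexed by these triples and whose rows are indexed by the solutions in the rectangle. We claim that its rank is less than $N$.

Let $\Delta$ be an $N\times N$ minor. Put $(x,y)=(u/U,u'/U)$ and $\psi(x,y)=\sqrt{f(Ux)/g(Uy)}$, so that $z/z'=\psi(x,y)$. Taking out factors from the rows and columns gives
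$$
|\Delta|\leq\left(U^{mk/2+m}(2Z)^{4k}\right)^N\left|\det\left(x^iy^j\psi(x,y)^l\right)\right|.
$$
By Lemma~\ref{lem:S}, the functions $x^iy^j\psi^l$ have bounded partial derivatives of any fixed order on $U^{-1}(J_P\times J_{P'})$, and our $N$ points lie within $O(1/M)$ of one of them, say $(x_0,y_0)$. Let $E$ be the least possible sum of the degrees of $N$ distinct monomials in two variables. Replace each function by its Taylor polynomial of degree $E-1$ at $(x_0,y_0)$, plus a remainder $O(M^{-E})$, and expand the determinant by multilinearity in the columns. A term in which the same monomial in $x-x_0$, $y-y_0$ is chosen twice vanishes, and every other term is $O(M^{-E})$. So the last determinant is $O(M^{-E})$.

With $h=4mk-1$, there are $h(h+1)/2\leq N$ monomials of degree less than $h$. Hence
$$
E\geq\frac{(h-1)h(h+1)}{3}\geq\frac{(4mk-2)^3}{3}\geq N\left(\frac{8mk}{3}-4\right).
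$$
By the choice of $M$, it follows that
$$
|\Delta|\ll_k\left(U^{mk/2+m}Z^{4k}M^{4-8mk/3}\right)^N\leq\left(U^mM^4T^{-8mk\eta/3}\right)^N.
$$
Now $U^mM^4$ is bounded by a power of $T$ which does not depend on $k$. If $k$ is large enough, we get $|\Delta|<1$ for large $T$, so $\Delta=0$. This proves the claim.

\medskip\noindent\emph{Step 2: an auxiliary curve.}
By Step 1 there is a non-zero polynomial $G\in\Z[x,y,t]$, made of the monomials $x^iy^jt^l$ with \eqref{eq:monomials}, such that $G(u,u',z/z')=0$ for every solution in the rectangle. By Cramer's rule we may take its coefficients to be at most $T^{O(1)}$ in absolute value.

The polynomial $g(y)t^2-f(x)$ is irreducible over $\Q$, because $f(x)$ and $g(y)$ are coprime and their quotient is not a square in $\Q(x,y)$. Its degree in $y$ is $2m$, so it divides neither $G(x,y,t)$ nor $G(x,y,-t)$. Therefore, substituting $f(x)/g(y)$ for $t^2$ in
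$$
g(y)^{4k}G(x,y,t)G(x,y,-t)
$$
gives a non-zero polynomial $H\in\Z[x,y]$, which vanishes at every solution in the rectangle. It has degree $O(1)$ and coefficients at most $T^{O(1)}$. By Gelfond's inequality, the same is true of its irreducible factors in $\Z[x,y]$.

\medskip\noindent\emph{Step 3: solutions on the curve.}
Let $H_0$ be a non-constant irreducible factor of $H$. If $\deg H_0\geq 2m$, the theorem of Bombieri and Pila shows that $H_0$ vanishes at $O(U^{1/(2m)}T^\eta)$ solutions.

Suppose that $\deg H_0<2m$. The pair $(P,P')$ is generic, so $\Q[x,y]/(f(x),g(y))$ is a field, with basis the monomials $x^iy^j$ for $0\leq i,j<2m$. The image of $H_0$ in this field is non-zero. Hence $f(x)$, $g(y)$ and $H_0(x,y)$ have no common complex zero, and the integer
$$
\rho=\Res_x\big(f,\Res_y(g,H_0)\big)
$$
is non-zero. It is at most $T^{O(1)}$ in absolute value, and it belongs to the ideal $(f(x),g(y),H_0)$ of $\Z[x,y]$. At a solution with $H_0(u,u')=0$, the integer $d$ divides $f(u)$ and $g(u')$, so it divides $\rho$. This leaves $O(T^\eta)$ values of $d$. By Lemma~\ref{lem:one}, each of them accounts for $O(T^{2\eta})$ solutions.

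Summing over the $O(1)$ factors $H_0$ completes the proof.
\end{proof}


\section{Proofs of the main results}
\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm1}]
We work in setting (I), where a datum of $\cP$ is determined by its prime $\ell$. By Lemma~\ref{lem:one}, a given field equals $K_{P,u}$ for $O(T^\eta)$ elements of $\cS$. By Lemma~\ref{lem:S}, the set $\cS$ therefore gives $\gg T^{2-4\eta}U$ different fields of the required sign, all with $|d_K|\leq CY$ for some constant $C\geq1$. By Proposition~\ref{prop:classes} they are counted by $N_m^\pm(CY)$, and also by $N_{2m}^\pm(CY)$ if $m$ is odd.

By \eqref{eq:UY} we have $Y=T^{2(m-e)}$ and
$$
T^2U\geq T^{(3m-2e-2)/m}=Y^{\vartheta(m,e)}.
$$
Given a large $X$, choose $T$ so that $CY=X$. Then $T\leq X$, and we obtain $\gg X^{\vartheta(m,e)-4\eta}$ fields. As $\eta$ can be taken arbitrarily small, the theorem follows.
\end{proof}

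\begin{proof}[Proof of Corollary~\ref{cor1}]
Let $e$ be the least prime factor of $m$. If $e=2$, then $m\geq 6=2e+2$. If $e\geq3$, then $m\geq e^2\geq 2e+2$. In both cases Theorem~\ref{thm1} applies, and $\vartheta(m,e)\geq 3/(2m)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
We work in setting (II). Here $Y=T^{2m-3}$ and $U\geq T^{1-9/(2m)}$, so that
\begin{equation}
\label{eq:balance}
T^2U\geq Y^{3/(2m)}.
\end{equation}
For $m\geq 27$ we have $\left(\frac58-\frac1{2m}\right)\left(1-\frac9{2m}\right)\geq\frac{655}{1296}>\frac12$, and hence
\begin{equation}
\label{eq:margin}
T^{1/2}U^{\frac38+\frac1{2m}}\leq U.
\end{equation}

By Lemma~\ref{lem:S} and the pigeonhole principle, there is a number $Z$ with $1\leq Z\leq T^m$ such that the set
$$
\cS_Z=\{(P,u)\in\cS : Z\leq z(P,u)<2Z\}
$$
has $\gg T^{2-4\eta}U$ elements. The corresponding fields satisfy $|d_K|\leq X$, where $X=CY/Z^2$ for some constant $C$. Each of them is ramified at a prime $\ell>T$, so $X>T$.

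Let $W$ be the number of pairs of elements $(P,u)$, $(P',u')$ of $\cS_Z$ with $\ell=\ell'$ and $K_{P,u}=K_{P',u'}$. By Lemma~\ref{lem:one}, any pair $(P,P')$ contributes $O(UT^\eta)$ to $W$. So, by Lemma~\ref{lem:generic}, the non-generic pairs contribute $O(T^{2+2\eta}U)$. There are $O(T^{5/2})$ triples $(\ell,\mu,\mu')$, hence $O(T^{5/2})$ generic pairs with $\ell=\ell'$. Proposition~\ref{prop:two} and \eqref{eq:margin} now give
$$
W\ll T^{2+2\eta}U+T^{5/2+5\eta}U^{\frac38+\frac1{2m}}Z^{3/m}\ll T^{2+5\eta}UZ^{3/m}.
$$

By the Cauchy--Schwarz inequality, the pair $(\ell,K_{P,u})$ takes at least $(\#\cS_Z)^2/W$ values on $\cS_Z$. By Lemma~\ref{lem:one}, each field occurs with $O(1)$ primes $\ell$. Using Proposition~\ref{prop:classes} and \eqref{eq:balance}, we conclude that
$$
N_m^\pm(X)\gg T^{2-13\eta}UZ^{-3/m}\geq T^{-13\eta}\left(Y/Z^2\right)^{3/(2m)}\gg X^{\frac3{2m}-13\eta}.
$$
Since $X>T$, this holds for arbitrarily large $X$, and $\eta$ can be taken arbitrarily small.
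\end{proof}

\begin{rmq}
In the last proof we have no control on $Z$ as a function of $T$, so we cannot prescribe $X$. This is why Theorem~\ref{thm2} is a statement about an upper limit only.
\end{rmq}


\section{Relation with the constructions of Yamamoto and Levin}
\label{sec:relation}

The binary quadratic form which takes the values $a$, $b$, $c$ at $(1,0)$, $(0,1)$, $(1,1)$ has discriminant
$$
D(a,b,c)=a^2+b^2+c^2-2ab-2bc-2ca.
$$
When this is a fundamental discriminant, one ideal class therefore contains ideals of norms $a$, $b$ and $c$. Their two quotients give two relations of the kind used by Yamamoto \cite{Yam}. Levin's form \eqref{eq:ternary} is $D(u^m,v^m,w^m)$; for $m=3$ it already appears in the work of Craig \cite{Cra}. Identity \eqref{eq:disc} reads
$$
\kappa^2f_P(u)=D(\lambda\kappa^2u^m,v^m,w^m).
$$
The condition $\lambda\kappa\mid v^m-w^m$ ensures that the extra factor does not spoil the relations: $\kappa^2$ can be removed from the discriminant, and the primes dividing $\lambda$ ramify. For fixed $P$, the curve $y^2=f_P(x)$ has the same shape as the single curve used in \cite{KL}. Our gain comes from using about $T^2$ such curves and proving that they give different fields.

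The sizes of $\lambda$ and $\kappa$ explain the exponents. Suppose that $v,w\asymp T$, $\lambda\asymp T^p$ and $\kappa\asymp T^q$, with $p+2q\leq m$. Then there are about $T^{3-(p+2q)/m}$ triples $(u,v,w)$, and the values $f_P(u)$ have size $T^{2m-2q}$. The ratio of these two exponents is
$$
\frac{3}{2m}+\frac{q-p}{2m(m-q)}.
$$
Levin's form is the case $p=q=0$. Up to $\eta$, Theorem~\ref{thm1} takes $p=2$, so that $\lambda$ determines $(v,w)$, and $q=e$, which is supplied by the factor $v^e-w^e$. When $m$ is prime only $e=1$ is available. Theorem~\ref{thm2} then moves a factor $T^{1/2}$ from $\lambda$ to $\kappa$, which gives $p=q=3/2$.


\end{document}
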